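\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\, \mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\ww}{\langle w\rangle}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\numberwithin{equation}{section}

\title[Steady Landau flows far from equilibrium]{Gaussian bounds and the Navier--Stokes--Fourier limit for steady Landau flows far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study steady solutions of the inhomogeneous Landau equation between two diffusely reflecting plates with arbitrary temperatures and tangential velocities. For hard potentials ($\gamma\in(0,1]$) and every Knudsen number, we prove that solutions exist and that all of them lie between two Gaussians. The mass, energy, and entropy densities are estimated, not assumed to be bounded. For every $\gamma\in[-3,1]$, including the Coulomb case, we construct solutions at small Knudsen number whose Gaussian bounds are independent of that number. They converge uniformly to the Couette flow of the compressible Navier--Stokes--Fourier system, and their fluxes obey the laws of Newton and Fourier in the limit. Neither the temperature ratio nor the Mach number of the plates is restricted.
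\end{abstract}

\maketitle

\section{Introduction}

The Landau equation describes particles that interact through grazing collisions. For a steady state depending on one space variable, the density $f(x,v)\geq 0$ solves
\begin{equation}\label{e:main}
v_1\partial_x f = Q(f,f), \qquad (x,v)\in (0,L)\times\R^3,
\end{equation}
where
\[
Q(g,f) = \nabla_v\cdot\left(\bar a^g\nabla_v f + \bar b^g f\right) = \tr\left(\bar a^g D_v^2 f\right) + \bar c^g f.
\]
The coefficients are convolutions in velocity:
\begin{gather*}
\bar a^g = a * g, \qquad a(z) = |z|^\gamma\left(|z|^2 I - z\otimes z\right),\\
\bar b^g = 2(|z|^\gamma z)*g, \qquad \bar c^g = \nabla_v\cdot \bar b^g = 2(\gamma+3)|z|^\gamma * g.
\end{gather*}
We take $\gamma\in[-3,1]$. In the Coulomb case $\gamma=-3$, the last formula becomes $\bar c^g = 8\pi g$. The range $\gamma\in(0,1]$ is that of \emph{hard potentials}. The equilibria are the Maxwellians
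\[
\M_{\rho,u,\theta}(v) = \rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/(2\theta)}.
\]

For hard potentials, Snelson \cite{Sn} proved that solutions of the time-dependent equation are smooth and lie between two Gaussians, provided that at every point
\begin{equation}\label{e:hydro}
\frac 1C \leq \int f\dd v\leq C, \qquad \int |v|^2 f\dd v\leq C,\qquad \int f\log f\dd v\leq C.
\end{equation}
The main question left by this conditional theory is whether \eqref{e:hydro} actually holds far from equilibrium. We answer it for the classical problems of heat transfer and Couette flow, and we use the resulting bounds to derive the fluid equations.

The plates at $x=0$ and $x=L$ have temperatures $\theta_0,\theta_1>0$ and velocities $U_0,U_1\in\{0\}\times\R^2$. We call these the \emph{wall data}. Set
\begin{gather*}
W_i(v) = \frac{e^{-|v-U_i|^2/(2\theta_i)}}{2\pi\theta_i^2},\\
j_0[f] = \int_{v_1<0}|v_1|f(0,v)\dd v,\qquad j_1[f] = \int_{v_1>0}v_1 f(L,v)\dd v.
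\end{gather*}
Each $W_i$ has unit flux in either direction. We impose diffuse reflection and fix the mass:
\begin{gather}
f(0,v) = j_0[f]W_0(v) \ \text{ for } v_1>0,\qquad f(L,v) = j_1[f]W_1(v) \ \text{ for } v_1<0,\label{e:bc}\\
\int_0^L\int_{\R^3} f\dd v\dd x = L.\label{e:mass}
\end{gather}
The scaling $f\mapsto \lambda f(\lambda x,v)$ reduces any width and any total mass to \eqref{e:mass}. The Knudsen number is $1/L$.

A \emph{weak solution} of \eqref{e:main}, or of a linear equation of the same type, will mean a distributional solution that is continuous on $[0,L]\times\R^3$, is bounded in modulus by some multiple of $\vv^{-10}$, and has $\nabla_v f\in L^2((0,L)\times B_R)$ for all $R$. A \emph{steady flow} is a nonnegative weak solution of \eqref{e:main} satisfying \eqref{e:bc} and \eqref{e:mass}.

Our first result holds at every Knudsen number.

\begin{theorem}\label{t:main}
Let $\gamma\in(0,1]$, and let $L>0$ and the wall data be arbitrary.
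\begin{enumerate}
\item[(a)] There is a constant $C$, depending only on $\gamma$, $L$, and the wall data, such that every steady flow satisfies
\begin{equation}\label{e:gauss}
C^{-1}e^{-C|v|^2}\leq f(x,v)\leq Ce^{-|v|^2/C},\qquad (x,v)\in[0,L]\times\R^3.
\end{equation}
In particular, \eqref{e:hydro} holds.
\item[(b)] A steady flow exists.
\end{enumerate}
\end{theorem}

Steady flows are locally H\"older continuous up to the plates, by Theorem \ref{t:holder} below. Given \eqref{e:gauss}, the Schauder bootstrap of \cite{HS,Sn}, which is local in $x$, shows that they are $C^\infty$ between the plates. Our proofs do not use this higher regularity.

To describe the limit $L\to\infty$, let $y=x/L$. The viscosity and heat conductivity of the Landau equation are
\[
\mu(\theta) = \mu_0\theta^{1-\gamma/2},\qquad \kappa(\theta) = \kappa_0\theta^{1-\gamma/2},
\]
where $\mu_0,\kappa_0>0$ are the Chapman--Enskog constants defined in \eqref{e:CE}. For planar flow with $u_1=0$, the steady compressible Navier--Stokes--Fourier system reads
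\begin{equation}\label{e:NSF}
(\rho\theta)'=0,\qquad \big(\mu(\theta)u'\big)'=0,\qquad \big(\kappa(\theta)\theta' + \mu(\theta)u\cdot u'\big)'=0,\qquad y\in(0,1).
\end{equation}
We impose $(u,\theta)=(U_i,\theta_i)$ at $y=i$, and $\int_0^1\rho\dd y=1$. This problem has exactly one solution with $\theta>0$. Indeed, if $s\in[0,1]$ is the variable with $\mathrm{d}s$ proportional to $\theta^{\gamma/2-1}\mathrm{d}y$, then $u$ and $\kappa_0\theta+\mu_0|u|^2/2$ are affine in $s$, so
\[
u = (1-s)U_0+sU_1,\qquad \theta = (1-s)\theta_0+s\theta_1+\frac{\mu_0}{2\kappa_0}|U_1-U_0|^2s(1-s).
\]

Our second result covers all potentials.

\begin{theorem}\label{t:limit}
Let $\gamma\in[-3,1]$, let the wall data be arbitrary, and let $(\rho,u,\theta)$ be the solution of \eqref{e:NSF} just described.
\begin{enumerate}
\item[(a)] There are $L_0$ and $C$, depending only on $\gamma$ and the wall data, such that for every $L\geq L_0$ there is a steady flow satisfying \eqref{e:gauss}.
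\item[(b)] Let $f_L$ be the flows from (a), or any other steady flows with $f_L\leq K\vv^{-10}$ and $\int f_L\dd v\geq 1/K$, for some $K$ independent of $L$. Then there is $\nu>0$ such that, as $L\to\infty$,
\[
\sup_{y\in[0,1],\,v\in\R^3} e^{\nu|v|^2}\left|f_L(Ly,v) - \M_{\rho(y),u(y),\theta(y)}(v)\right|\to 0.
\]
Moreover, the shear stress and the energy flux, which do not depend on $x$, satisfy
\[
L\int v_1v_\perp f_L\dd v\to -\mu(\theta)u',\qquad \frac L2\int v_1|v|^2f_L\dd v\to -\kappa(\theta)\theta'-\mu(\theta)u\cdot u'.
\]
\end{enumerate}
\end{theorem}

In the Coulomb case, this derives Fourier's law with the conductivity $\kappa_0\theta^{5/2}$ of plasma physics, for any ratio $\theta_1/\theta_0$. For hard potentials, the constant in Theorem \ref{t:main} is uniform on compact ranges of $L$. The two theorems together therefore give steady flows for all $L\geq1$ with a single constant in \eqref{e:gauss}.

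The difficulty in Theorem \ref{t:main} is that the conserved pressure $\int v_1^2f\dd v$ does not see particles moving parallel to the plates. We use test functions that are sharply concave across $\{v_1=0\}$ to measure how collisions scatter such particles. We then show that particles emitted by a plate keep the diffusion elliptic across the whole gap. With the entropy inequality, this gives $\rho\in L^2_x$, which is enough to close a weighted $L^4$ estimate when $\gamma>0$. Theorem \ref{t:limit} needs no Hilbert expansion and no boundary layer. Under any fixed a priori bound, the total entropy production is $O(1/L)$. This forces the solution toward the fluid limit, so the bound cannot be attained, and a degree argument gives existence.

We do not prove uniqueness. In particular, we do not exclude further steady flows whose bounds deteriorate as $L\to\infty$. The case of $\gamma\leq0$ and moderate $L$ is not covered, and nothing is claimed about the time-dependent problem.

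\subsection{Related work}

Conditional regularity under \eqref{e:hydro} began with the H\"older estimate of Golse--Imbert--Mouhot--Vasseur \cite{GIMV}. It was developed by Cameron--Silvestre--Snelson \cite{CSS} and Henderson--Snelson \cite{HS} for soft potentials, and by Snelson \cite{Sn} for hard potentials. Our Gaussian barriers come from \cite{CSS,Sn}. Estimates up to the boundary are due to Silvestre \cite{Si} and Zhu \cite{Zh}.

Unconditional results for large data are scarce. The homogeneous equation was treated by Desvillettes--Villani \cite{DV} and Guillen--Silvestre \cite{GS}. For the inhomogeneous equation, singularities can form when $\gamma>\sqrt3$ \cite{BCGJVY}; see \cite{GHS} for obstructions in the physical range. Global solutions with large data are known for the Landau--Fermi--Dirac model \cite{GH}, and Zhu \cite{Zh2} recently obtained unconditional bounds for the time-dependent hard-sphere Boltzmann equation in one space dimension.

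The steady solutions of the Landau equation that we know of in the literature are close to a Maxwellian. They include the weak shock profiles of Albritton--Bedrossian--Novack \cite{ABN} and the boundary-driven states of Kim--Seo \cite{KS}. For the cutoff Boltzmann equation in a slab, Arkeryd--Cercignani--Illner \cite{ACI} and Arkeryd--Nouri \cite{AN} constructed measure and $L^1$ solutions for large data, without regularity or a fluid limit. The fluid limit in a slab was studied by Esposito--Lebowitz--Marra \cite{ELM}. See also \cite{EGKM,EGMW} for non-isothermal walls and \cite{DLY} for Couette flow. These last four works require small temperature variation or small shear. To our knowledge, Theorem \ref{t:limit} is the first derivation of \eqref{e:NSF} from a Boltzmann or Landau equation for arbitrary wall data.

Several other tools are borrowed. The multiplier with a jump in \eqref{e:jump} is a steady relative of the functional of Bony \cite{Bo} and Cercignani \cite{Ce}. Lemma \ref{l:D} follows the method of Desvillettes \cite{De} and Carrapatoso--Desvillettes--He \cite{CDH}. The passage to the limit is a version of the moment method of Bardos--Golse--Levermore \cite{BGL}.

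\subsection{Notation}

We write $\vv=(1+|v|^2)^{1/2}$ and $v_\perp=(0,v_2,v_3)$. In double integrals, $z=v-w$ and $f_*=f(x,w)$. The symbols $\nabla$ and $D^2$ act in velocity, and integrals with no measure indicated are over velocities. We set
\[
\rho=\int f,\qquad m_k=\int\vv^kf,\qquad P_k=\int v_1^2\vv^{k-1}f,
\]
and we drop the superscript in $\bar a^f,\bar b^f,\bar c^f$. The relation $A\lesssim B$ means $A\leq CB$, where the dependence of $C$ is specified in each section. All constants are uniform for wall data in compact sets.

\section{Preliminaries}

In this section $\gamma\in[-3,1]$, and \eqref{e:mass} is not used. A continuous function $g$ on $[0,L]\times\R^3$ is \emph{$K$-admissible} if
\[
0\leq g\leq K\vv^{-10},\qquad \rho_g(x):=\int g\geq 1/K.
\]
Unless we say otherwise, constants depend on $\gamma$, $K$, and the wall data, but not on $L$. A $K$-admissible function cannot concentrate near a line: for some $\delta>0$,
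\begin{equation}\label{e:line}
\int_{\operatorname{dist}(w,\Sigma)\geq\delta} g(x,w)\dd w\geq\delta\qquad\text{for every $x$ and every line }\Sigma\subset\R^3.
\end{equation}

\begin{lemma}\label{l:abc}
If $g$ is $K$-admissible, then
\[
\bar a^g\gtrsim\vv^\gamma I,\qquad |\bar a^g|+\bar a^gv\cdot v+\vv|\bar b^g|+\vv^2\bar c^g\lesssim\vv^{\gamma+2}.
\]
As $|v|\to\infty$, both $\tr\bar a^g$ and $\bar b^g\cdot v$ equal $(2\rho_g+o(1))|v|^{\gamma+2}$, uniformly in $x$. If $\gamma>0$, these estimates depend only on $\delta$ in \eqref{e:line} and on a bound for $\int\vv^3g$.
\end{lemma}

\begin{proof}
For a unit vector $e$, we have $a(z)e\cdot e=|z|^\gamma\operatorname{dist}(w,v+\R e)^2$. Half of the mass in \eqref{e:line} lies in a fixed ball, which gives the lower bound. For the rest, use $a(z)v\cdot v=|z|^\gamma|v\times z|^2=|z|^\gamma|v\times w|^2$ and split the integrals at $|z|=|v|/2$. The inner part is of lower order because of the decay of $g$. In the outer part, expand $z$ around $v$. If $\gamma>0$, no splitting is needed, and only moments of order at most three appear.
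\end{proof}

The adjoint of $Q(g,\cdot)$ is $\LL^g\phi=\tr(\bar a^gD^2\phi)-2\bar b^g\cdot\nabla\phi$. If $h$ is a weak solution of $v_1\partial_xh=Q(g,h)+S$ with $S$ locally bounded, then
\begin{equation}\label{e:chain}
\begin{split}
\frac{\mathrm{d}}{\mathrm{d}x}\int v_1\phi\,\beta(h)&=\int(v_1\partial_x\phi+\LL^g\phi)\beta(h)\\
&\quad+\int\phi\Big[\bar c^g\big(h\beta'(h)-\beta(h)\big)-\beta''(h)\bar a^g\nabla h\cdot\nabla h+S\beta'(h)\Big]
\end{split}
\end{equation}
in the integrated sense on $[0,L]$. Here $\beta\in C^{1,1}$, and $\phi$ is Lipschitz in $x$, $C^2$ in $v$, and compactly supported in $v$. This is the usual chain rule, proved by mollification \cite[Section 2]{Zh}. By cutting off in $v$, we also use it for polynomially growing $\phi$ whenever $\beta(h)$ decays fast enough. In particular,
\begin{equation}\label{e:Gamma}
\begin{gathered}
\int Q(f,f)\phi=\frac12\iint ff_*\,\Gamma\phi,\\
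\Gamma\phi:=\tr\big[a(z)(D^2\phi(v)+D^2\phi(w))\big]-4|z|^\gamma z\cdot(\nabla\phi(v)-\nabla\phi(w)).
\end{gathered}
\end{equation}

We quote the local boundary estimate of Silvestre \cite{Si} and Zhu \cite{Zh}, specialized to steady planar solutions.

\begin{theorem}\label{t:holder}
Let $h$ be bounded, with $\nabla h\in L^2$, and let it solve
\[
v_1\partial_xh=\nabla\cdot(A\nabla h)+B\cdot\nabla h+S\quad\text{in }(0,L)\times B_{R+1},
\]
where $\lambda^{-1}I\leq A\leq\lambda I$ and $|B|\leq\lambda$. Suppose that its incoming traces are restrictions of $C^1$ functions $h_0,h_1$. Then
\[
\|h\|_{C^\alpha([0,L]\times B_R)}\leq C\big(\|h\|_{L^\infty}+\|S\|_{L^\infty}+\|h_0\|_{C^1}+\|h_1\|_{C^1}\big),
\]
with $\alpha>0$ and $C$ depending only on $\lambda$, $R$, and a lower bound for $L$.
\end{theorem}

\begin{lemma}\label{l:linear}
Let $g$ be $K$-admissible. There are positive constants $\nu$, $R$, $\Lambda$, $C$, depending only on the wall data and the estimates of Lemma \ref{l:abc}, with the following property. Let $\chi=\mathbf 1_{B_R}(v)$, let $k\geq0$ be continuous, and let $j_0,j_1\geq0$. Then
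\begin{equation}\label{e:linear}
v_1\partial_xf=Q(g,f)+\Lambda\chi(k-f),\qquad\text{with incoming values } j_0W_0 \text{ and } j_1W_1,
\end{equation}
has a unique weak solution, and
\[
0\leq f\leq C\big(j_0+j_1+\|\chi k\|_{L^\infty}\big)e^{-\nu|v|^2}.
\]
The radius $R$ may be taken as large as we wish.
\end{lemma}

\begin{proof}
For $\Psi=e^{-\nu|v|^2}$, we have
\[
Q(g,\Psi)=\big(4\nu^2\bar a^gv\cdot v-2\nu\tr\bar a^g+\bar c^g\big)\Psi,\qquad \LL^g\vv^2=2\tr\bar a^g-4\bar b^g\cdot v.
\]
By Lemma \ref{l:abc}, both expressions are negative for $|v|\geq R$, if $\nu$ is small and $R$ is large. We also take $\nu$ so small that $W_i\lesssim\Psi$. For large $\Lambda$, we then have
\begin{equation}\label{e:barrier}
Q(g,\Psi)-\Lambda\chi\Psi<-\chi\Psi,\qquad \LL^g\vv^2-\Lambda\chi\vv^2<0\qquad\text{everywhere.}
\end{equation}
Existence, with the stated bound, follows from the first inequality by elliptic regularization; see Appendix \ref{s:A}.

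Let $h$ be the difference of two solutions. Use \eqref{e:chain} with $\phi=\vv^2$ and $\beta(h)=(h^2+\eps^2)^{1/2}-\eps$, and let $\eps\to0$. This gives
\[
\frac{\mathrm{d}}{\mathrm{d}x}\int v_1\vv^2|h|\leq\int\big(\LL^g\vv^2-\Lambda\chi\vv^2\big)|h|.
\]
The incoming values of $h$ vanish, so $\int v_1\vv^2|h|$ is nonpositive at $x=0$ and nonnegative at $x=L$. By \eqref{e:barrier}, $h=0$.
\end{proof}

\begin{proposition}\label{p:gauss}
Let $f$ and $g$ be $K$-admissible, and let $f$ be a weak solution of $v_1\partial_xf=Q(g,f)$ satisfying \eqref{e:bc}. Then $f\lesssim e^{-\nu|v|^2}$. If $f\geq\delta$ on $[0,L]\times B_{1/2}(2e_1)$, then \eqref{e:gauss} holds with a constant depending also on $\delta$. This hypothesis is always true with $\delta=ce^{-CL}$.
\end{proposition}

\begin{proof}
At each plate $\int|v_1|f=2j_i[f]$, so admissibility gives $1\lesssim j_i[f]\lesssim1$. The upper bound is Lemma \ref{l:linear} with $k=f$.

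For the lower bounds, we use a comparison principle. Suppose that $\Psi$ decays as $|v|\to\infty$, lies below $f$ on the incoming boundary, and satisfies $v_1\partial_x\Psi\leq\tr(\bar a^gD^2\Psi)$ wherever $\Psi>f$. Then $h=\Psi-f$ satisfies $v_1\partial_xh\leq Q(g,h)-\bar c^gh$ on $\{h>0\}$. Formula \eqref{e:chain}, with $\phi=1$ and $\beta(h)=(h-\eps)_+^2$, shows that $\nabla(h-\eps)_+=0$ for every $\eps>0$. Hence $\Psi\leq f$.

Let $v_0=2e_1$ and $\zeta=(1-|v-v_0|^2)_+$. On $\{\zeta>0\}$ we have $v_1\geq1$ and
\[
\tr(\bar a^gD^2\zeta^2)\geq c|v-v_0|^2-C\zeta\geq-C\zeta^2.
\]
So $\Psi=ce^{-Cx}\zeta^2$ is a valid barrier, which proves the last assertion. Next, for $|v-v_0|\geq1/2$ and large $A$, Lemma \ref{l:abc} gives
\[
4A^2\bar a^g(v-v_0)\cdot(v-v_0)\geq2A\tr\bar a^g.
\]
Thus $\Psi=c\min\{\delta,1\}e^{-A|v-v_0|^2}$ is also a valid barrier.
\end{proof}

Now let $f$ be a steady flow. Since $\Gamma\phi=0$ for $\phi=1,v,|v|^2$, the fluxes
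\[
\int v_1f=0,\qquad p=\int v_1^2f,\qquad \tau=\int v_1v_\perp f,\qquad q=\frac12\int v_1|v|^2f
\]
are independent of $x$. The first vanishes by \eqref{e:bc}. Since $f\not\equiv0$, we have $p>0$, so $f$ is $K$-admissible for some $K$. By Proposition \ref{p:gauss}, it is positive and has Gaussian decay. This qualitative information justifies the computations below. The entropy dissipation is
\begin{equation}\label{e:D}
D(x)=4\int\bar a\nabla\sqrt f\cdot\nabla\sqrt f-\int\bar cf=\frac12\iint ff_*|z|^\gamma\big|z\times(\nabla\log f-\nabla\log f_*)\big|^2.
\end{equation}

\begin{lemma}\label{l:flux}
With constants depending only on the wall data, every steady flow satisfies
\[
\int_0^LD\dd x\lesssim|\tau|+|q|,\qquad j_0[f]+j_1[f]+|\tau|+|q|+\int|v_1|\vv^2f(0,v)\dd v\lesssim p.
\]
\end{lemma}

\begin{proof}
By \eqref{e:chain}, the derivative of $\int v_1f\log f$ is $-D$. Jensen's inequality and \eqref{e:bc} give the Darroz\`es--Guiraud inequalities
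\begin{equation}\label{e:DG}
\int v_1f\log(f/W_0)\Big|_{x=0}\leq0\leq\int v_1f\log(f/W_1)\Big|_{x=L}.
\end{equation}
Hence $\int_0^LD\dd x\leq\int v_1f\log(W_0/W_1)$, which is a linear combination of $\tau$ and $q$.

The particles emitted by each plate contribute a fixed multiple of $j_i[f]$ to $p$, so $j_i[f]\lesssim p$. Evaluating $q$ at the two plates and discarding the absorbed particles gives $-Cj_1[f]\leq q\leq Cj_0[f]$. The absorbed energy flux at $x=0$ is the emitted flux minus $q$, so it is $O(p)$ as well. This also bounds $\tau$.
\end{proof}

\section{Hydrodynamic bounds}

In this section, $\gamma\in(0,1]$ and we prove Theorem \ref{t:main}(a). Given a steady flow, we replace it by $p^{-1}f(p^{-1}x,v)$. The new solution is defined on $(0,\ell)$ with $\ell=pL$, and
\[
P_1=p=1,\qquad\int_0^\ell\rho\dd x=L.
\]
Until we undo this scaling, constants depend only on $\gamma$, the wall data, an upper bound for $L$, and the exponent $k$ when it appears. By Lemma \ref{l:flux}, the quantities $j_i[f]$, $P_2(0)$, and $\int_0^\ell D\dd x$ are bounded.

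For $k\geq2$, put $r=\max\{\vv,\ww\}$ and
\[
\Xi_k=|z|^{\gamma+2}r^{k-2},\qquad T_k=v_1^2\vv^{k+\gamma-2}+w_1^2\ww^{k+\gamma-2},\qquad X_k=\iint ff_*\Xi_k.
\]
By \eqref{e:Gamma},
\begin{equation}\label{e:taylor}
|D^2\phi|\lesssim\vv^{k-2}\quad\Longrightarrow\quad|\Gamma\phi|\lesssim\Xi_k.
\end{equation}
The next lemma gives a small test function that controls all of $\Xi_k$, up to an error carrying a factor $v_1^2$ or $w_1^2$.

\begin{lemma}\label{l:psi}
For $k\geq2$ and small $\eta>0$, there is a smooth function $\psi_k(v)$ such that $|\psi_k|\leq\eta|v_1|\vv^{k-1}$ and
\[
\Gamma\psi_k\leq-\tfrac14\Xi_k+C_\eta T_k\quad\text{for all }v,w,\qquad\qquad\Gamma\psi_k\leq C\eta\,\Xi_k\quad\text{if }|z|\geq r/2.
\]
The constant $C$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
Let $\Theta(t)=\eta(\sqrt{t^2+\eta^2}-\eta)$. Then $0\leq\Theta\leq\e|t|$, $|\Theta'|\leq\eta$, and $0<\Theta''\leq1$, with $\Theta''\geq1/3$ on $[-\eta,\eta]$. Define $\psi_k=-\vv^k\Theta(t)$, where $t=v_1/\vv$. With $n=e_1-tv/\vv$, we have
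\[
|\nabla\psi_k|\lesssim\eta\vv^{k-1},\qquad D^2\psi_k=-\vv^{k-2}\big(\Theta''(t)\,n\otimes n+O(\eta)\big).
\]
Each of the two Hessian terms in $\Gamma\psi_k$ is therefore at most $C\eta\Xi_k$. If $|z|\geq r/2$, the same is true of the gradient term. This proves the second inequality.

For the first inequality, assume by symmetry that $r=\vv$. If $\max\{|v_1|,|w_1|\}\geq\eta r$, then $\Xi_k\leq C_\eta T_k$, and \eqref{e:taylor} suffices. Otherwise $\Theta''\geq1/3$ and $n=e_1+O(\eta)$ at $v$, so
\[
\tr\big(a(z)D^2\psi_k(v)\big)\leq-\tfrac13\Xi_k+|z|^\gamma z_1^2r^{k-2}+C\eta\Xi_k.
\]
If $|z|\geq r/2$, then $|z_1|\leq4\eta|z|$, and we are done. If $|z|<r/2$, then on the segment $[v,w]$ the weight is comparable to $r$ and $n=e_1+O(\eta)$. The gradient term is then at most $C|z|^\gamma z_1^2r^{k-2}+C\eta\Xi_k$. Finally, $|z|^\gamma z_1^2r^{k-2}\lesssim T_k$ in this case.
\end{proof}

\begin{lemma}\label{l:first}
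We have $P_2\lesssim1$, $\rho\gtrsim1$, $j_0[f]\gtrsim1$, and
\[
\ell+\int_0^\ell(X_2+m_{\gamma+2})\dd x\lesssim1.
\]
Moreover, $m_{k+\gamma}\lesssim X_k+\rho$ for every $k\geq2$.
\end{lemma}

\begin{proof}
Let $\phi=v_1\vv+A\psi_2$. By \eqref{e:taylor} and Lemma \ref{l:psi}, we can choose $A$ large, independently of $\eta$, so that $\Gamma\phi\leq-\Xi_2+C_\eta T_2$. Then fix $\eta\leq1/(2A)$. The flux $Z=\int v_1\phi f$ lies between $P_2/2$ and $3P_2/2$. Since $\gamma\leq1$,
\[
Z'\leq-\tfrac12X_2+C\rho\int v_1^2\vv^\gamma f\leq-\tfrac12X_2+C\rho Z.
\]
Since $Z(0)$ and $\int_0^\ell\rho\dd x$ are bounded, Gr\"onwall's lemma bounds $P_2$ and $\int_0^\ell X_2\dd x$.

For a large fixed $R$, we now have $\int_{|v|>R}v_1^2f\leq P_2/R\leq1/2$. As $p=1$, it follows that $\int_{B_R}f\geq1/(2R^2)$ at every $x$. This gives $\rho\gtrsim1$ and $\ell\lesssim1$. Restricting $X_k$ to $|w|\leq R$ and $|v|\geq2R$ gives $m_{k+\gamma}\lesssim X_k+\rho$. Finally, at $x=0$,
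\[
1=p^2\leq\int|v_1|f\int|v_1|^3f\lesssim j_0[f]
\]
by Lemma \ref{l:flux}.
\end{proof}

Next, we show that the particles emitted at $x=0$ prevent degeneracy throughout the gap.

\begin{lemma}\label{l:elliptic}
The function $f$ satisfies \eqref{e:line} with $\delta\gtrsim1$. In particular, $\bar a\gtrsim I$.
\end{lemma}

\begin{proof}
With $A$ to be chosen, define
\[
E(x)=\exp\Big(A\int_0^xm_{\gamma+2}\Big),\qquad\lambda(x)=\exp\Big(A\int_x^\ell m_{\gamma+2}\Big).
\]
By Lemma \ref{l:first}, both functions take values between $1$ and a constant. Let
\[
\zeta=(v_1-\lambda(x))_+,\qquad\phi=E\zeta^4\vv^{-8}.
\]
On $\{\zeta>0\}$, we have $v_1\geq1$ and $v_1/\zeta\geq1$, and
\[
v_1\partial_x\phi=Am_{\gamma+2}\,v_1\Big(1+\frac{4\lambda}\zeta\Big)\phi\geq Am_{\gamma+2}\frac{v_1^2}\zeta\phi.
\]
Use $D^2\phi/\phi=D^2\log\phi+\nabla\log\phi\otimes\nabla\log\phi$, together with $|z|\leq2\vv\ww$ and $|z_1|\leq2v_1\ww$, to obtain
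\[
\frac{\LL^f\phi-\bar c\phi}\phi\geq\int f_*|z|^\gamma\left(\frac{4|z_\perp|^2}{\zeta^2}-C\frac{v_1}\zeta\ww^2\right)\dd w.
\]
The bracket can be negative only if $|z_\perp|\lesssim v_1\ww$. In that case $|z|^\gamma\lesssim v_1\ww^\gamma$. The right side is therefore at least $-Cm_{\gamma+2}v_1^2/\zeta$, with $C$ independent of $A$. Taking $A=C$, we get $v_1\partial_x\phi+\LL^f\phi-\bar c\phi\geq0$.

Apply \eqref{e:chain} with the concave function $\beta(f)=\sqrt{f+\eps}-\sqrt\eps$, and let $\eps\to0$. We find that $\int v_1\phi\sqrt f$ is nondecreasing in $x$. Since $j_0[f]\gtrsim1$, it is bounded below by a positive constant. By Cauchy--Schwarz, the $\delta$-neighborhood of a line $\Sigma$ contributes at most $C\delta p^{1/2}$ to this integral. The complement contributes at most $C(\int_{\operatorname{dist}(v,\Sigma)\geq\delta}f)^{1/2}$. Taking $\delta$ small proves \eqref{e:line}. Since $\gamma>0$, it follows that $\bar a\geq\delta^{\gamma+3}I$.
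\end{proof}

Beyond this point we do not know the outgoing values at the plates in advance, so we use multipliers with a jump. Fix $x_0\in(0,\ell)$ and set $\sigma=\operatorname{sign}(x_0-x)$. Suppose that $\phi=\phi_0(v)+\sigma\phi_1(v)$ is nonnegative with polynomial growth, and let $Z=\int v_1\phi f^n$ for some $n\geq1$. Then $Z(0)-Z(\ell)$ is bounded above by the contribution of the incoming particles. Integrating on each side of $x_0$ gives
\begin{equation}\label{e:jump}
2\int v_1\phi_1f^n(x_0,v)\dd v\leq C+\int_0^\ell Z'\dd x,
\end{equation}
where $Z'$ is the derivative away from $x_0$.

\begin{lemma}\label{l:moments}
For every $k\geq4$, we have $\sup_xP_k+\int_0^\ell m_k\dd x\lesssim1$.
\end{lemma}

\begin{proof}
We start with a Povzner inequality. For $\phi=\Phi(\vv^2)$,
\[
\tr(a(z)D^2\phi)-4|z|^\gamma z\cdot\nabla\phi=4|z|^\gamma\Big[(\ww^2-\vv^2)\Phi'+|v\times w|^2\Phi''\Big].
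\]
Take $\phi=\vv^k$ and add the same expression with $v$ and $w$ exchanged. If $\vv\geq B\ww$, the sum is at most
\[
2k|z|^\gamma\vv^k\big(-1+CB^{-2}+CB^{2-k}\big).
\]
Thus, for a large $B\geq2$, we have $\Gamma\vv^k\leq-c\,\Xi_k$ outside the set $\mathcal N=\{B^{-1}\leq\vv/\ww\leq B\}$. Note that $|z|\geq r/2$ outside $\mathcal N$.

Now let $\phi=\vv^k+A\psi_k+\eps\sigma v_1\vv^{k-1}$. Choose $A$ large, so that $\psi_k$ compensates the bound \eqref{e:taylor} for $\vv^k$ on $\mathcal N$. Then choose $\eta$ and $\eps$ small. By Lemma \ref{l:psi}, we obtain $\phi\geq0$ and
\[
\Gamma\phi\leq-c\,\Xi_k+CT_k\mathbf 1_{\mathcal N}.
\]
Splitting at $\vv=R$ and using $\gamma\leq1$, we have
\[
\iint_{\mathcal N}ff_*T_k\lesssim R^k\rho+R^{-2}m_{\gamma+2}P_k.
\]
By \eqref{e:jump} and Lemma \ref{l:first},
\[
2\eps P_k(x_0)+c\int_0^\ell X_k\dd x\leq CR^k+CR^{-2}\sup_xP_k.
\]
Take the supremum over $x_0$ and then choose $R$ large. The bound on $m_k$ follows from $m_{k+\gamma}\lesssim X_k+\rho$.
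\end{proof}

It remains to exclude thin dense layers of particles with $v_1$ near zero.

\begin{lemma}\label{l:pointwise}
We have $\sup_xm_3\lesssim1$.
\end{lemma}

\begin{proof}
\emph{Step 1: Integrability in $x$.} Since $\rho=-\int v_1\partial_{v_1}f$, Lemma \ref{l:elliptic} and \eqref{e:D} give
\[
\rho^2\leq4p\int|\nabla\sqrt f|^2\lesssim D+\iint ff_*|z|^\gamma\leq D+\eps\rho^2+C_\eps X_2.
\]
Hence $\int_0^\ell\rho^2\dd x\lesssim1$. Let $N=1+m_5$. We have $m_5\leq\rho^{1-5/k}m_k^{5/k}$ for every large $k$, so Lemma \ref{l:moments} bounds $N$ in $L^s(0,\ell)$ for every $s<2$.

\emph{Step 2: An energy inequality.} Define
\[
G=\vv^{12}f^2,\qquad Y=\int v_1^2\vv^{-1}G^2,\qquad\mathcal D=\int\bar a\nabla G\cdot\nabla G,\qquad V(v)=\int f_*\ww^2|z|^\gamma\dd w.
\]
Note that $\int|\nabla G|^2\lesssim\mathcal D$ and $\vv^{-2}|\bar a|+\vv^{-1}|\bar b|+\bar c\lesssim V$. Use \eqref{e:chain} and \eqref{e:jump} with $\beta(f)=f^4$ and $\phi=\vv^{24}+\frac12\sigma v_1\vv^{23}$. This gives
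\begin{equation}\label{e:energy}
Y(x_0)+c\int_0^\ell\mathcal D\dd x\leq C+C\int_0^\ell\!\int VG^2\dd v\dd x.
\end{equation}

\emph{Step 3: The potential term.} We claim that, with $s_0=4/(2+\gamma)<2$,
\begin{equation}\label{e:potential}
\int VG^2\leq\eps\mathcal D+C_\eps N^{s_0}Y.
\end{equation}
Fix $w$ and $d\in(0,1]$. The vector field $z_1|z|^{-\gamma}a(z)e_1$ is tangent to the spheres centered at $w$, and its divergence is $|z|^2-3z_1^2$. Multiply this divergence by $|z|^{\gamma-2}G^2$ and integrate by parts on $\{|z|>d\}$. There is no boundary term, and we obtain
\[
\int_{|z|>d}|z|^\gamma G^2\dd v\leq3J+2J^{1/2}\Big(\int a(z)\nabla G\cdot\nabla G\dd v\Big)^{1/2},\qquad J=\int_{|z|>d}|z|^{\gamma-2}z_1^2G^2\dd v.
\]
For $|z|>d$ we have $|z|^{\gamma-2}\lesssim d^{\gamma-2}\ww/\vv$, and for $|z|\leq d$ we have $|z|^\gamma\lesssim d^\gamma\ww/\vv$. Integrate against $\ww^2f_*$, and use Young's inequality and $P_6\lesssim1$:
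\[
\int VG^2\leq\eps\mathcal D+C_\eps\Big[d^{\gamma-2}NY+(d^{\gamma-2}+d^\gamma N)\int\vv^{-1}G^2\Big].
\]
Another integration by parts gives
\[
\int\vv^{-1}G^2=-\int v_1\partial_{v_1}(\vv^{-1}G^2)\lesssim Y+(Y\mathcal D)^{1/2}.
\]
Choose $d=N^{-1/(2+\gamma)}$. Then $d^{\gamma-2}N=N^{s_0}$ and $d^{\gamma-2}\leq d^\gamma N=N^{s_0/2}$, and \eqref{e:potential} follows.

\emph{Step 4: Interpolation.} We claim that
\begin{equation}\label{e:nash}
Y\leq\int\vv G^2\leq\eps\mathcal D+C_\eps.
\end{equation}
Partition $\R^3$ into cubes $\mathcal Q$ of side $d\approx(\eps/\vv)^{1/2}$. On at least half of each cube, $|v_1|\geq d/4$. By Chebyshev's inequality, $f\lesssim d^{-5}\int_{\mathcal Q}v_1^2f$ on at least a quarter of $\mathcal Q$. Poincar\'e's inequality then gives
\[
\int_{\mathcal Q}\vv G^2\lesssim\eps\int_{\mathcal Q}|\nabla G|^2+C_\eps\Big(\int_{\mathcal Q}v_1^2\vv^9f\Big)^4.
\]
Summing over the cubes and using $P_{10}\lesssim1$ proves \eqref{e:nash}.

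\emph{Step 5: Conclusion.} Fix $s\in(s_0,2)$. For any $A\geq1$, we have $N^{s_0}\leq A^{s_0}+A^{s_0-s}N^s$. By \eqref{e:energy}, \eqref{e:potential}, and Step 1,
\[
\sup_xY+c\int_0^\ell\mathcal D\dd x\leq C+CA^{s_0-s}\sup_xY+CA^{s_0}\int_0^\ell Y\dd x.
\]
Take $A$ large, and absorb the last term by \eqref{e:nash}. We conclude that $\sup_xY\lesssim1$. Finally, by H\"older's inequality,
\[
m_3\leq Y^{1/4}\Big(\int|v_1|^{-2/3}\vv^{-11/3}\dd v\Big)^{3/4}\lesssim1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(a)]
We have shown that $\rho\approx1$ after rescaling. Hence $\ell\approx L$, which means that the original pressure satisfies $p\approx1$. Return to the original scaling. Then $m_3$ and $j_i[f]$ are bounded, and \eqref{e:line} holds with $\delta\gtrsim1$. So Lemmas \ref{l:abc} and \ref{l:linear} apply with constants that do not involve $\|f\|_{L^\infty}$.

Let $S$ be the supremum of $f$ on $[0,L]\times B_R$, with $R$ from Lemma \ref{l:linear}. Taking $g=k=f$ in that lemma gives $f\lesssim(1+S)e^{-\nu|v|^2}$. By Theorem \ref{t:holder}, the $C^\alpha$ norm of $f$ on $[0,L]\times B_{R+1}$ is at most $C(1+S)$, where $C$ now also depends on a lower bound for $L$. Averaging over a velocity ball of radius $d\leq1$, we get
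\[
S\leq Cd^\alpha(1+S)+Cd^{-3}\sup_x\rho.
\]
For small $d$, this bounds $S$. Thus $f$ is $K$-admissible with a controlled constant $K$, and Proposition \ref{p:gauss} gives \eqref{e:gauss}.
\end{proof}

\section{The fluid limit}

We return to $\gamma\in[-3,1]$. In this section, $f$ is a $K$-admissible steady flow with $L\geq1$, and constants depend on $\gamma$, $K$, and the wall data. Let $\M_f(x,\cdot)$ be the Maxwellian with the same mass, momentum, and energy as $f(x,\cdot)$. Its parameters lie in a fixed compact set, and its mean velocity has zero first component.

\begin{lemma}\label{l:D}
Let $\zeta=\sqrt{f/\M_f}$. For almost every $x$,
\[
\int\vv^\gamma\M_f\big((\zeta-1)^2+|\nabla\zeta|^2+|v\times\nabla\zeta|^2\big)\lesssim D.
\]
\end{lemma}

\begin{proof}
After a bounded change of variables, we may assume that $\M_f=\M_{1,0,1}$ and that $\int v\otimes vf$ is diagonal, with entries $t_1,t_2,t_3$ summing to $3$. Since $f$ is bounded, $t_j\gtrsim1$. Define
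\[
\xi=\nabla\log f+v=2\nabla\log\zeta,\qquad\mathcal R(v,w)=z\times(\xi(v)-\xi(w)).
\]
Then $2D=\iint ff_*|z|^\gamma|\mathcal R|^2$. Integration by parts gives
\[
\int f\xi=0,\qquad\int v_jf\xi=(t_j-1)e_j,\qquad\int fv\times\xi=\int v_jfv\times\xi=0.
\]
Therefore
\begin{equation}\label{e:R}
\int\mathcal Rf_*\dd w=v\times\xi,\qquad\int w_j\mathcal Rf_*\dd w=-t_j\,e_j\times\xi-(t_j-1)\,v\times e_j.
\end{equation}
Integrating the second identity against $v_kf$ yields $\iint v_kw_j\mathcal Rff_*=(t_j-t_k)e_j\times e_k$. Hence $|t_j-1|\lesssim D^{1/2}$, by Cauchy--Schwarz. We also have $\int\ww^2|z|^{-\gamma}f_*\dd w\lesssim\vv^{-\gamma}$. So \eqref{e:R} implies
\[
|\xi|^2+|v\times\xi|^2\lesssim\vv^2D+\vv^{-\gamma}\int f_*|z|^\gamma|\mathcal R|^2\dd w.
\]
Multiplying by $\vv^\gamma f$ and integrating bounds the two gradient terms.

The measure $\vv^\gamma\M_f\dd v$ is a bounded perturbation of a uniformly log-concave one, so it satisfies a Poincar\'e inequality. Thus $\int\vv^\gamma\M_f(\zeta-c)^2\lesssim D$ for some $c\geq0$. Since $\int f=\int\M_f=1$,
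\[
|1-c^2|\leq\int\big|\sqrt f-c\sqrt{\M_f}\big|\big(\sqrt f+c\sqrt{\M_f}\big)\lesssim(1+c)D^{1/2}.
\]
This gives $|1-c|\lesssim D^{1/2}$ and finishes the proof.
\end{proof}

Since $\M_f$ is even in $v_1$, it carries no shear stress and no energy flux. Lemma \ref{l:D} and the Gaussian upper bound therefore give $(|\tau|+|q|)^2\lesssim D(x)$ for almost every $x$. Integrating over $(0,L)$ and using Lemma \ref{l:flux}, we obtain the key estimate
\begin{equation}\label{e:small}
|\tau|+|q|+\int_0^LD\dd x\lesssim\frac1L.
\end{equation}

We now define the transport coefficients. Let $\M_*=\M_{1,0,1}$ and $\langle h,\phi\rangle=\int\M_*h\phi$. Let $\mathcal H$ be the Hilbert space with norm
\[
\|h\|_{\mathcal H}^2=\int\vv^\gamma\M_*\big(h^2+|\nabla h|^2+|v\times\nabla h|^2\big).
\]
Radial cutoffs and mollification show that $C_c^\infty$ is dense in $\mathcal H$. The Dirichlet form of the linearized collision operator,
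\[
\mathcal E(h,\phi)=\frac12\iint\M_*(v)\M_*(w)\,a(z)\big(\nabla h(v)-\nabla h(w)\big)\cdot\big(\nabla\phi(v)-\nabla\phi(w)\big),
\]
is continuous on $\mathcal H$. It satisfies $\mathcal E(h,h)\gtrsim\|h\|_{\mathcal H}^2$ whenever $h$ is orthogonal to $1,v,|v|^2$ for $\langle\cdot,\cdot\rangle$ \cite{DL,Gu}. The functions
\[
A_i=v_1v_i\quad(i=2,3),\qquad B=\tfrac12v_1(|v|^2-5)
\]
satisfy this orthogonality condition. By the Lax--Milgram theorem, there are unique $\hat A_i,\hat B\in\mathcal H$ satisfying the same condition, such that $\mathcal E(\hat A_i,\cdot)=\langle A_i,\cdot\rangle$ and $\mathcal E(\hat B,\cdot)=\langle B,\cdot\rangle$. We set
\begin{equation}\label{e:CE}
\mu_0=\langle A_2,\hat A_2\rangle=\langle A_3,\hat A_3\rangle>0,\qquad\kappa_0=\langle B,\hat B\rangle>0.
\end{equation}
All mixed products, such as $\langle A_2,\hat A_3\rangle$ and $\langle A_i,\hat B\rangle$, vanish by reflection symmetry.

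The next proposition contains Theorem \ref{t:limit}(b). We allow the wall data to vary because the existence proof needs this.

\begin{proposition}\label{p:limit}
Let $f_n$ be $K$-admissible steady flows with $L_n\to\infty$, and suppose that their wall data converge. Then the conclusions of Theorem \ref{t:limit}(b) hold, with $(\rho,u,\theta)$ the solution of \eqref{e:NSF} for the limiting wall data.
\end{proposition}

\begin{proof}
The limit problem has a unique solution, so we may pass to subsequences freely. Write $\M_n=\M_{f_n}$.

\emph{Step 1: Local equilibrium.} By Proposition \ref{p:gauss} and Theorem \ref{t:holder}, the functions $f_n$ and $\M_n$ have a common Gaussian upper bound and a common modulus of continuity in $(x,v)$, up to the plates. By Lemma \ref{l:D} and \eqref{e:small},
\[
\int_0^{L_n}\!\int\vv^\gamma\big(\sqrt{f_n}-\sqrt{\M_n}\big)^2\dd v\dd x\to0.
\]
This integral is taken in the unscaled variable $x$, so equicontinuity implies
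\begin{equation}\label{e:localeq}
\sup_{x,v}e^{\nu|v|^2}|f_n-\M_n|\to0\quad\text{for some }\nu>0.
\end{equation}

\emph{Step 2: Compactness in $y$.} From now on, we regard all functions as functions of $y=x/L_n\in[0,1]$. Let $h_n=2L_n(\sqrt{f_n/\M_n}-1)$. By Lemma \ref{l:D} and \eqref{e:small},
\begin{equation}\label{e:hn}
\int_0^1\!\int\vv^\gamma\M_n\big(h_n^2+|\nabla h_n|^2+|v\times\nabla h_n|^2\big)\dd v\dd y\lesssim1.
\end{equation}
Let $\phi(v)$ be a polynomial or belong to $C_c^\infty$. Since $a(z)z=0$, we may replace $\log f_n$ by $\log(f_n/\M_n)$ in the symmetric form of the collision operator. This gives
\begin{equation}\label{e:moment}
\frac{\mathrm{d}}{\mathrm{d}y}\int v_1\phi f_n=-\int\sqrt{\M_nf_n}\,\nabla h_n\cdot\Big(\int a(z)\big(\nabla\phi(v)-\nabla\phi(w)\big)f_n(w)\dd w\Big)\dd v.
\end{equation}
By \eqref{e:hn}, the right side is bounded in $L^2(0,1)$.

Let $(\rho_n,u_n,\theta_n)$ be the parameters of $\M_n$, and take $\phi=v_1$, $v_1v_\perp$, and $v_1|v|^2$. By \eqref{e:localeq}, the corresponding fluxes differ by $o(1)$, uniformly in $y$, from
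\[
\rho_n\theta_n,\qquad\rho_n\theta_nu_n,\qquad\rho_n\theta_n(|u_n|^2+5\theta_n).
\]
The first flux is constant, and all three are bounded in $H^1(0,1)$. Hence $(\rho_n,u_n,\theta_n)$ converges uniformly to some $(\rho,u,\theta)\in H^1(0,1)$, with $\rho\theta$ constant, $u_1=0$, and $\int_0^1\rho\dd y=1$. Let $\M=\M_{\rho,u,\theta}$. After decreasing $\nu$, we have $e^{\nu|v|^2}(f_n-\M)\to0$ uniformly. At $y=i$, condition \eqref{e:bc} shows that $\M$ is a multiple of $W_i$ on a half-space. Therefore $(u,\theta)=(U_i,\theta_i)$ there.

\emph{Step 3: The constitutive laws.} By \eqref{e:hn}, $h_n$ and $\nabla h_n$ converge weakly in $L^2_{\mathrm{loc}}$ to some $h$ and $\nabla h$, and the weighted functions in \eqref{e:hn} converge weakly in $L^2$. Write
\[
h(y,v)=\tilde h\Big(y,\frac{v-u(y)}{\sqrt{\theta(y)}}\Big).
\]
Then $\tilde h(y,\cdot)\in\mathcal H$ for almost every $y$. We have
\[
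L_n(f_n-\M_n)=\tfrac12\big(\sqrt{f_n}+\sqrt{\M_n}\big)\sqrt{\M_n}\,h_n,
\]
so the velocity moments of this function converge weakly to those of $\M h$. In particular, $\int v_1\M h=0$, and the constant limits $\bar\tau$ of $L_n\tau_n$ and $\bar q$ of $L_nq_n$ satisfy
\begin{equation}\label{e:fluxlimit}
\bar\tau_i=\rho\theta\langle A_i,\tilde h\rangle,\qquad\bar q-u\cdot\bar\tau=\rho\theta^{3/2}\langle B,\tilde h\rangle.
\end{equation}

We can also pass to the limit in \eqref{e:moment}, since every factor other than $\sqrt{\M_n}\nabla h_n$ converges strongly, with a Gaussian bound on their product. Because $\rho\theta$ is constant,
\[
v_1\partial_y\M=\M\Big(\sum_{i=2,3}u_i'A_i+\theta^{-1/2}\theta'B\Big),
\]
where $A_i$ and $B$ are evaluated at $(v-u)/\sqrt\theta$. After changing variables, the limit of \eqref{e:moment} becomes
\[
\Big\langle\sum_{i=2,3}u_i'A_i+\theta^{-1/2}\theta'B,\ \phi\Big\rangle=-\rho\,\theta^{\gamma/2}\mathcal E(\tilde h,\phi).
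\]
By separability and density, for almost every $y$ this holds for all $\phi\in\mathcal H$. Taking $\phi=\hat A_i$ and $\phi=\hat B$ gives
\[
\mu_0u_i'=-\rho\theta^{\gamma/2}\langle A_i,\tilde h\rangle,\qquad\kappa_0\theta^{-1/2}\theta'=-\rho\theta^{\gamma/2}\langle B,\tilde h\rangle.
\]
Together with \eqref{e:fluxlimit}, this says that
\[
\bar\tau=-\mu(\theta)u',\qquad\bar q=-\kappa(\theta)\theta'-\mu(\theta)u\cdot u'.
\]
Since $\bar\tau$ and $\bar q$ are constants, $(\rho,u,\theta)$ solves \eqref{e:NSF}.
\end{proof}

\section{Existence}

We use the following form of the Leray--Schauder theorem \cite{GD}. Let $\mathcal C$ be a closed convex subset of a Banach space, and let $\mathcal U\subset\mathcal C$ be relatively open. Consider a continuous homotopy of maps $\overline{\mathcal U}\to\mathcal C$ with relatively compact range and with no fixed point on the relative boundary $\partial\mathcal U$. If one end of the homotopy is a constant map with value in $\mathcal U$, then the other end has a fixed point.

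Our Banach space consists of the continuous functions on $[0,L]\times\R^3$ for which $\|g\|=\sup\vv^{10}|g|$ is finite. We take
\[
\mathcal C=\{g\geq0:\ g\text{ satisfies \eqref{e:mass}}\},\qquad\mathcal U_K=\{g\in\mathcal C:\ \|g\|<K,\ \min\rho_g>1/K\}.
\]
Let $\mathcal W$ be the segment of wall data along which $(U_1,\theta_1)$ moves linearly to $(U_0,\theta_0)$. Let $\M_0=\M_{1,U_0,\theta_0}$.

\begin{proposition}\label{p:degree}
Suppose that $\M_0\in\mathcal U_K$ and that no steady flow with wall data in $\mathcal W$ lies on $\partial\mathcal U_K$. Then $\mathcal U_K$ contains a steady flow for the given wall data.
\end{proposition}

\begin{proof}
Fix $\Lambda$ and $\chi$ as in Lemma \ref{l:linear}, with $R$ so large that $\int\chi g\geq1/(2K)$ for all $K$-admissible $g$. For $k\geq0$, let $S_gk$ be the solution of \eqref{e:linear} with $j_i=j_i[k]$. This extends to a linear, positivity-preserving operator in $k$. Define
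\[
\mathcal I(k)=j_0[k]+j_1[k]+\Lambda\int_0^L\!\int\chi k\dd v\dd x.
\]
Integrating \eqref{e:linear} gives the balance of mass
\begin{equation}\label{e:I}
\mathcal I(S_gk)=\mathcal I(k).
\end{equation}

For $g\in\overline{\mathcal U}_K$, $t\in[0,1]$, and wall data in $\mathcal W$, the function $g_t=(1-t)g+t\M_0$ is $K$-admissible. By Lemma \ref{l:linear} and Theorem \ref{t:holder}, the functions $S_{g_t}g$ form a relatively compact set. They depend continuously on $g$, $t$, and the wall data. Indeed, \eqref{e:chain} with $\beta(h)=h^2$ bounds their velocity gradients locally in $L^2$, so every limit solves the limiting problem, which has a unique solution. By \eqref{e:I}, $\mathcal I$ is bounded below on the closure of this compact set. The total mass is therefore bounded below on it as well. Thus
\[
T_t(g)=\frac{L\,S_{g_t}g}{\int_0^L\int S_{g_t}g\dd v\dd x}
\]
is a compact continuous family of maps into $\mathcal C$.

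If $T_t(f)=f$, then $S_{f_t}f$ is a multiple of $f$, and \eqref{e:I} shows that the multiple is one. So $f$ satisfies \eqref{e:bc}, \eqref{e:mass}, and
\begin{equation}\label{e:homotopy}
v_1\partial_xf=(1-t)Q(f,f)+tQ(\M_0,f).
\end{equation}
We deform $T_0$ to a constant map in three stages.

First, keep $t=0$ and move the wall data along $\mathcal W$ until the two plates are identical. The fixed points are steady flows, so by hypothesis they avoid $\partial\mathcal U_K$.

Second, increase $t$ to $1$. A fixed point $f$ satisfies \eqref{e:gauss} for some constant, by Proposition \ref{p:gauss}. Since $\bar a^{\M_0}\nabla\M_0+\bar b^{\M_0}\M_0=0$, equation \eqref{e:homotopy} gives
\[
\frac{\mathrm{d}}{\mathrm{d}x}\int v_1f\log\frac f{\M_0}=-(1-t)D-t\int f\,\bar a^{\M_0}\nabla\log\frac f{\M_0}\cdot\nabla\log\frac f{\M_0}.
\]
Both $W_i$ are now multiples of $\M_0$. By \eqref{e:DG}, the integral of the left side over $(0,L)$ is nonnegative. For $t>0$, it follows that $f=c(x)\M_0$. Then \eqref{e:homotopy} shows that $c$ is constant, and \eqref{e:mass} gives $f=\M_0\in\mathcal U_K$.

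Third, consider $(1-s)T_1+s\M_0$ for $s\in(0,1]$. Write $S=S_{\M_0}$, and note that $S\M_0=\M_0$. A fixed point satisfies $g=\lambda Sg+s\M_0$ for some $\lambda\geq0$. Applying $\mathcal I$ shows that $\lambda<1$. The function $h=g-s(1-\lambda)^{-1}\M_0$ solves $h=\lambda Sh$, so $|h|\leq\lambda S|h|$. By \eqref{e:I}, $\mathcal I(|h|)=0$. All the data in the problem defining $S|h|$ then vanish, and so $h=0$. By \eqref{e:mass}, $g=\M_0$ once more.

At $s=1$ the map is constant, and the Leray--Schauder theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(b)]
The constant in Theorem \ref{t:main}(a) is uniform on $\mathcal W$. For large $K$, every steady flow with wall data in $\mathcal W$ therefore lies in $\mathcal U_K$, and Proposition \ref{p:degree} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
Part (b) is contained in Proposition \ref{p:limit}. For (a), note that the solution of \eqref{e:NSF} depends continuously on the wall data. So we can fix $K$ such that, for all wall data in $\mathcal W$, this solution satisfies
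\[
\vv^{10}\M_{\rho,u,\theta}\leq K/2,\qquad\rho\geq2/K.
\]
In particular, $\M_0\in\mathcal U_K$.

Suppose that there were steady flows $f_n\in\partial\mathcal U_K$ with $L_n\to\infty$ and wall data in $\mathcal W$. Along a subsequence, the wall data converge. Proposition \ref{p:limit} then gives $\|f_n\|<K$ and $\min\rho_{f_n}>1/K$ for large $n$, a contradiction. By Proposition \ref{p:degree}, there is a steady flow $f_L\in\mathcal U_K$ for every large $L$.

These flows converge uniformly to a positive local Maxwellian. After increasing $L_0$, they are therefore bounded below on $[0,L]\times B_{1/2}(2e_1)$, independently of $L$. Proposition \ref{p:gauss} gives \eqref{e:gauss} with a constant independent of $L$.
\end{proof}

\appendix

\section{Solvability of the linear problem}\label{s:A}

Here we construct the solution in Lemma \ref{l:linear}. Let $f_b=(1-x/L)j_0W_0+(x/L)j_1W_1$. In $\Omega_n=(0,L)\times B_n$, consider the Dirichlet problem
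\[
-\frac1n\partial_x^2f+v_1\partial_xf-\tr(\bar a^gD^2f)-\bar c^gf+\Lambda\chi f=\Lambda\chi k,\qquad f=f_b\ \text{ on }\partial\Omega_n.
\]

\emph{Step 1: Approximate solutions.} This equation is uniformly elliptic, with continuous leading coefficients. By \eqref{e:barrier}, the equation for $f/\Psi$ has a zeroth-order coefficient of the favorable sign. By \cite[Theorem 9.30]{GT}, there is a unique solution $f_n$ that is continuous on $\overline\Omega_n$ and belongs to $W^{2,s}_{\mathrm{loc}}$ for all finite $s$. The maximum principle and \eqref{e:barrier} give
\[
0\leq f_n\leq C\big(j_0+j_1+\|\chi k\|_{L^\infty}\big)\Psi.
\]

\emph{Step 2: The incoming values.} Fix $v_0$ with first component $2d>0$, and take $n$ large. On $(0,L)\times B_d(v_0)$, the operator $-n^{-1}\partial_x^2+v_1\partial_x-\tr(\bar a^gD^2\,\cdot\,)$ sends $f_n-f_b$ to a function that is bounded independently of $n$. Compare $\pm(f_n-f_b)$ with $Ax+B|v-v_0|^2$, choosing first $B$ and then $A$ large. This gives
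\[
|f_n(x,v_0)-f_b(x,v_0)|\leq Ax,
\]
with $A$ independent of $n$ and locally uniform in $v_0$. The same argument applies at $x=L$.

\emph{Step 3: The limit.} Testing the equation with $f_n$ times the square of a cutoff bounds $\nabla f_n$ in $L^2_{\mathrm{loc}}((0,L)\times\R^3)$. A weak-$*$ limit $f$ solves \eqref{e:linear} in distributions and inherits the bounds of Steps 1 and 2. In particular, it has the prescribed incoming traces. Apply \eqref{e:chain} with $\beta(f)=f^2$ on interior intervals that exhaust $(0,L)$. Since $f$ is bounded, this shows that $\nabla f\in L^2((0,L)\times B_R)$ for every $R$. By Theorem \ref{t:holder}, $f$ is continuous up to the boundary, so it is a weak solution.

\end{document}
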